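\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
{\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\K{{\mathbb K}}
\def\cC{{\mathcal C}}\def\cD{{\mathcal D}}\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cHom{{\mathcal Hom}}\def\bu{\bullet}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\GK}{GKdim}

\title{Sklyanin algebras of every dimension:\\ the Feigin--Odesskii algebras at all values of the parameter}
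\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The elliptic algebras $Q_{n,k}(E,\tau)$ of Feigin and Odesskii extend the three dimensional Sklyanin algebras to any number $n$ of generators. Odesskii conjectured that they always have the Hilbert series of a polynomial ring in $n$ variables. This was known for $k=1$ and for $\tau$ of infinite order. We prove the conjecture in full. We also show that, for all values of the parameters, $Q_{n,k}(E,\tau)$ is a Koszul, Artin--Schelter regular, Calabi--Yau noetherian domain, and that it is finite over its centre exactly when $\tau$ has finite order or $k=n-1$. The main results hold over algebraically closed fields of any characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}

A graded algebra with $n$ generators of degree one is called \emph{PHS} if its Hilbert series is $(1-t)^{-n}$. The Sklyanin algebra $Q^{p,q,r}$ has generators $x,y,z$ and relations
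$$
pyz+qzy+rxx=pzx+qxz+ryy=pxy+qyx+rzz=0 .
$$
It is always Koszul, and it is PHS unless two of $p,q,r$ vanish or $p^3=q^3=r^3$. This is the main theorem of Iyudu and Shkarin \cite{IS}, who reproved by Gr\"obner bases a result of Artin, Tate and Van den Bergh \cite{ATV1}. We treat the same questions for any number of generators.

Let $n>k\geq1$ be coprime, let $\Lambda=\Z+\Z\eta$ with ${\rm Im}\,\eta>0$, and put $E=\C/\Lambda$ and $e(z)=e^{2\pi iz}$. Let $\theta_\alpha$, $\alpha\in\Z/n$, be the standard theta functions of order $n$ \cite[Proposition 2.6]{CKS1}. The function $\theta_\alpha$ has simple zeros at the points of $-\frac\alpha n\eta+\frac1n\Z+\Z\eta$ and no other zeros, and
\begin{equation}\label{theta}
\theta_\alpha(z+\tfrac1n)=e(\tfrac\alpha n)\theta_\alpha(z),\qquad
\theta_\alpha(z+\tfrac\eta n)=c\,e(-z)\theta_{\alpha+1}(z)
\end{equation}
with a constant $c\neq0$ independent of $\alpha$. For $\tau\in\C\setminus\frac1n\Lambda$, the algebra $Q_{n,k}(E,\tau)$ of Feigin and Odesskii \cite{OF89} has generators $x_i$, $i\in\Z/n$, and relations
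$$
\sum_{m\in\Z/n}\frac{\theta_{j-i+(k-1)m}(0)}{\theta_{j-i-m}(-\tau)\,\theta_{km}(\tau)}\,x_{j-m}x_{i+m}=0\qquad(i,j\in\Z/n).
$$
For $\tau\in\frac1n\Lambda$ it is defined by passing to the limit \cite[\S3.3]{CKS1}. The algebras $Q_{3,1}(E,\tau)$ are the algebras $Q^{p,q,r}$ attached to smooth cubics.

Odesskii \cite[Introduction]{Od} conjectured that $Q_{n,k}(E,\tau)$ is PHS for all $E$ and $\tau$. For $k=1$, Tate and Van den Bergh \cite{TV} proved this, and showed that the algebra is a Koszul regular noetherian domain. For general $k$ the best result I know is due to Chirvasitu, Kanda and Smith \cite{CKS2}. They proved that the algebra is PHS and Koszul if $\tau$ has infinite order in $E$ (or lies in $\frac1n\Lambda$), and that it is Artin--Schelter regular for all but countably many $\tau$. Whether the regular algebras with $k\neq1$ are noetherian domains is an open question in Rogalski's survey \cite{Ro}. We remove the restrictions on $\tau$ and answer this question.

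\begin{theorem}\label{main1}
For all $n$, $k$, $E$ and $\tau$, the algebra $Q_{n,k}(E,\tau)$ is PHS and Koszul.
\end{theorem}

\begin{theorem}\label{main2}
For all $n$, $k$, $E$ and $\tau$, the algebra $Q_{n,k}(E,\tau)$ is a noetherian domain. It is Artin--Schelter regular of dimension $n$, Auslander regular, Cohen--Macaulay and $n$-Calabi--Yau. It is a finite module over its centre if and only if $\tau$ has finite order in $E$ or $k=n-1$.
\end{theorem}

The homological conditions are taken in the graded sense and are recalled in Section~\ref{s2}. That section also defines, over any algebraically closed field, the \emph{elliptic algebra} $Q(\cV,h,P)$. It depends on a stable bundle $\cV$ on an elliptic curve, a point $h\neq0$ and a line bundle $P$. Both theorems are deduced from the following one.

\begin{theorem}\label{main3}
Let $Q=Q(\cV,h,P)$ be an elliptic algebra over an algebraically closed field, with $\cV$ of rank $n$ and degree $d$.
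\begin{itemize}\itemsep=-2pt
\item[\rm(a)] $Q$ is PHS and Koszul.
\item[\rm(b)] $Q$ is a noetherian domain. It is Artin--Schelter regular of dimension $n$, Auslander regular and Cohen--Macaulay.
\item[\rm(c)] If $h$ has finite order, then $Q$ is finite over its centre. If $h$ has infinite order and $d\not\equiv1\pmod n$, then $Q$ satisfies no polynomial identity.
\end{itemize}
\end{theorem}

Only smooth curves are considered, so the cases of \cite{IS} that correspond to singular cubics are not reproved here.

As in \cite{IS}, we bound the Hilbert series from above by a spanning set and from below by deformation, and only then prove Koszulity. The new step is the upper bound. A stable bundle is an extension of two stable bundles whose slopes are its Farey neighbours, and we show that the algebra factors accordingly. This gives an induction on the rank in which the order of $h$ plays no role. The lower bound is taken from \cite{CKS2}.

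Several other ingredients come from earlier work. The description of elliptic $R$-matrices by stable bundles is due to Polishchuk \cite{Po1}; see also \cite{BK}. Homomorphisms between elliptic algebras with different $(n,k)$ appear in \cite{OF93} and \cite[\S3]{Od}. Three dimensional Sklyanin algebras are treated as $\Z$-algebras in \cite{BP} and \cite[Chapter 4]{PP}. Finiteness over the centre for $\tau$ of finite order is stated by Odesskii and Feigin in \cite{OF95} (see \cite[\S3]{Od}); our proof does not use that paper. The case $k=1$ is in \cite{ATV2,ST,TV}. Reduction to a finite field as a way of proving the noetherian property goes back to \cite{ATV1,TV}.

Section~\ref{s2} contains definitions and known facts, and Section~\ref{s3} the preliminary lemmas. Theorem~\ref{main3}(a) is proved in Section~\ref{s4}. Points of finite order are treated in Section~\ref{s5}, and the proof of Theorem~\ref{main3} is completed in Section~\ref{s6}. Theorems~\ref{main1} and~\ref{main2} are deduced in Section~\ref{s7}.

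\section{General background}\label{s2}

Throughout, $\K$ is an algebraically closed field and $X$ is an elliptic curve over $\K$. We fix a non-zero regular differential on $X$ in order to take residues, and identify ${\rm Pic}^0X$ with $X$ by $p\mapsto\cO(p-0)$.

\subsection{Regular algebras}

Let $Q$ be a connected graded noetherian algebra of global dimension $n<\infty$. For a finitely generated graded left or right module $M\neq0$, let $j(M)$ be the least $i$ with $\Ext^i(M,Q)\neq0$. The algebra $Q$ is
\begin{itemize}\itemsep=-2pt
\item \emph{Auslander regular} if $j(N)\geq i$ for every non-zero graded submodule $N$ of every $\Ext^i(M,Q)$;
\item \emph{Cohen--Macaulay} if $j(M)+\GK M=\GK Q$ for all $M$;
\item \emph{Artin--Schelter regular} if $\GK Q<\infty$, $j(\K)=n$ and $\dim\Ext^n(\K,Q)=1$.
\end{itemize}
We shall use the following two published results.

\begin{theorem}[Stafford and Zhang \cite{SZ}]\label{sz}
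A connected graded noetherian PI algebra of finite global dimension is an Auslander regular, Cohen--Macaulay domain, and is a finite module over its centre.
\end{theorem}

\begin{theorem}[Chirvasitu, Kanda and Smith {\cite[Theorem 1.1]{CKS2}}]\label{cks}
If $\tau$ has infinite order in $E$, then $Q_{n,k}(E,\tau)$ is PHS.
\end{theorem}

\subsection{Stable bundles}

The \emph{type} of a vector bundle on $X$ is the pair (rank, degree). Put
$$\chi(\cF,\cG)=\rk\cF\deg\cG-\rk\cG\deg\cF.$$
The following facts are standard; see \cite{At} and \cite[Chapter 14]{Po2}. A bundle is stable if and only if its endomorphisms are scalars, and then its rank and degree are coprime. For a coprime type, the determinant is a bijection from isomorphism classes of stable bundles to line bundles of the given degree. Serre duality reads $\Ext^1(\cF,\cG)=\Hom(\cG,\cF)^*$. If $\cF$ and $\cG$ are stable and non-isomorphic and $\chi(\cF,\cG)\geq0$, then $\dim\Hom(\cF,\cG)=\chi(\cF,\cG)$ and $\Hom(\cG,\cF)=0$.

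\begin{lemma}\label{farey}
Let $\cF,\cG$ be stable with $\chi(\cF,\cG)=1$, and let $f:\cF\to\cG$ be non-zero. If $\rk\cF<\rk\cG$, then $f$ embeds $\cF$ as a subbundle with stable quotient. If $\rk\cF>\rk\cG$, then $f$ is surjective with stable kernel. If the ranks are equal, then both are $1$, and $f$ vanishes at exactly one point.
\end{lemma}

\begin{proof}
Let $\rk\cF<\rk\cG$. Let $\cD$ be the stable bundle of rank $\rk\cG-\rk\cF$ with determinant $\det\cG\otimes\det\cF^{-1}$. Since $\chi(\cF,\cD)=1$, there is a non-split extension $0\to\cF\to\cG'\to\cD\to0$. We have $\Hom(\cD,\cG')=0$. By Serre duality the connecting map $\Hom(\cF,\cD)\to\Ext^1(\cF,\cF)$ is non-zero, so $\Hom(\cF,\cG')=\K$. Hence $\End\cG'=\K$ and $\cG'\cong\cG$. As $f$ is unique up to a scalar, the first claim follows. The second is dual, and the third is clear.
\end{proof}

\subsection{The Szeg\H o kernel and elliptic algebras}

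Let $\cU,\cU'$ be non-isomorphic stable bundles of the same type. Then $\cHom(\cU,\cU')\boxtimes\cHom(\cU',\cU)$ has no cohomology on $X\times X$. It therefore has a unique rational section
$$
r(p,q):\ \cU_p\otimes\cU'_q\longrightarrow\cU_q\otimes\cU'_p
$$
which is regular off the diagonal, has a simple pole along it, and has the identity as its residue in $p$ at $p=q$. We call $r$ the \emph{kernel} of the pair $(\cU,\cU')$.

For fixed $q$, the kernel is a morphism $\cU\otimes\cU'_q\to\cU_q\otimes\cU'(q)$. It is the only such morphism with residue the identity, since $\Hom(\cU,\cU')=0$. Bases of the constant factors $\cU'_q$ and $\cU_q$ turn it into a matrix whose \emph{entries} are morphisms $\cU\to\cU'(q)$. By uniqueness, $r$ is compatible with translations of $X$ and with tensoring both bundles by the same line bundle.

Fix a point $h\in X\setminus\{0\}$ and put $p_i=ih$.

\begin{definition}
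A \emph{string} $\cV^\bu$ is a sequence $(\cV^i)_{i\in\Z}$ of stable bundles of one type such that $\det\cV^{i+1}\cong\det\cV^i\otimes\cO(h-0)$. Let $r_i$ be the kernel of $(\cV^i,\cV^{i+1})$, and put
$$
V_i=\cV^i_{p_i},\qquad R_i=\im r_i(p_{i+1},p_i)\subseteq V_i\otimes V_{i+1}.
$$
The $\Z$-algebra $A=A(\cV^\bu)=\bigoplus_{i\leq j}A_{ij}$ is generated by the spaces $A_{i,i+1}=V_i$ with relations $R_i$. Thus $A_{ii}=\K1_i$, and $A_{ij}$ is the quotient of $V_i\otimes\dots\otimes V_{j-1}$ by the subspace generated by $R_i,\dots,R_{j-2}$.
\end{definition}

A string is determined up to isomorphism by any one of its terms, and that term can be prescribed. For a string of rank one, $r_i(\,\cdot\,,p_i)$ is a non-zero section of a line bundle isomorphic to $\cO(p_{i+1})$. Hence
\begin{equation}\label{rank1}
\begin{array}{l}
\text{in rank one, $r_i(\,\cdot\,,p_i)$ has a simple pole at $p_i$, a simple zero at $p_{i+1}$,}\\
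\text{and no other zeros or poles.}
\end{array}
\end{equation}
In particular $R_i=0$ in rank one.

Write $\K_i$ for the simple left or right $A$-module at $i$. We call $A$ \emph{Koszul} if $\Tor^A_s(\K_i,\K_j)=0$ for $j\neq i+s$.

Now let $\cV$ be stable of rank $n$ and degree $d$, and let $P\in{\rm Pic}^0X$ satisfy $nP=(1-d)h$. Put $\sigma(p)=p-h$ and $\Phi\cF=\sigma^*\cF\otimes P$. For a bundle $\cF$ of type $(a,b)$,
\begin{equation}\label{shift}
\det\Phi\cF\otimes\det\cF^{-1}=bh+aP\quad\text{in }{\rm Pic}^0X .
\end{equation}
So $\cV^i=\Phi^i\cV$ is a string, and every string arises in this way up to isomorphism. We have $V_{i+1}=V_i\otimes P_{p_{i+1}}$. Thus all the $V_i$ are identified, up to scalars, with the fibre $V$ of $\cV$ at $0$. The spaces $R_i$ all become the same subspace $R\subseteq V\otimes V$.

\begin{definition}
The \emph{elliptic algebra} $Q(\cV,h,P)$ is $Q=T(V)/(R)$.
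\end{definition}

By construction $A_{ij}=Q_{j-i}$, and right $A$-modules are graded right $Q$-modules. In particular, $Q$ is Koszul if and only if $A$ is.

\begin{remark}\label{family}
Suppose that $X$, $h$ and the $\cV^i$ are defined over a noetherian ring and give a string in every geometric fibre. The cohomology vanishing which defines $r_i$ then holds in every fibre. So $r_i$ is defined over the ring and commutes with base change. The same is then true of the finitely generated modules $A_{ij}$.
\end{remark}

\section{Elementary observations}\label{s3}

\subsection{Two properties of the kernel}

\begin{lemma}\label{funct}
Let $\cF^\bu$ and $\cG^\bu$ be strings with $\chi(\cF^0,\cG^0)=1$, and let $f_i:\cF^i\to\cG^i$ be non-zero morphisms. Then
$$
r^{\cG}_i(p,q)\,(f_i\otimes f_{i+1})=(f_i\otimes f_{i+1})\,r^{\cF}_i(p,q).
$$
Hence the $f_i$ induce a homomorphism $A(\cF^\bu)\to A(\cG^\bu)$.
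\end{lemma}

\begin{proof}
Write $f:\cF\to\cG$ and $f':\cF'\to\cG'$ for $f_i$ and $f_{i+1}$. Fix $q$, and let $\delta$ be the difference of the two sides. The residues cancel, so the entries of $\delta$ lie in $\Hom(\cF,\cG')$.

Suppose that $\rk\cF<\rk\cG$. The cokernels of $f$ and $f'$ are stable and have the same type and determinant, so they are isomorphic. Let $\pi:\cG\to\cD$ and $\pi':\cG'\to\cD$ be the two projections. The map $(1\otimes\pi')r^\cG(1\otimes f')$ has residue $1\otimes\pi'f'=0$. Its entries therefore lie in $\Hom(\cG,\cD)=\K\pi$, and they vanish on $f(\cF)$. It follows that $(1\otimes\pi')\delta=0$. So the entries of $\delta$ lie in $\Hom(\cF,\cF')=0$.

Suppose that $\rk\cF>\rk\cG$. Now the kernels of $f$ and $f'$ are isomorphic. Let $\iota:\cC\to\cF$ and $\iota':\cC\to\cF'$ be their embeddings. The map $(f\otimes1)r^\cF(\iota\otimes1)$ has residue zero. Its entries lie in $\Hom(\cC,\cF')=\K\iota'$, so they are killed by $f'$. It follows that $\delta(\iota\otimes1)=0$. So the entries of $\delta$ lie in $\Hom(\cG,\cG')=0$.

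If both ranks are $1$, then $\cG=\cF(p')$ and $\cG'=\cF'(p')$ for the same point $p'$. The claim holds because $r$ is compatible with tensoring by $\cO(p')$.
\end{proof}

The next lemma provides a rewriting rule. Here the \emph{same} bundle $\cC$ is embedded in both members of the pair.

\begin{lemma}\label{exch}
Let $r$ be the kernel of $(\cU,\cU')$. Let $\cC$ be stable, with $\chi(\cC,\cU)=1$ and $\rk\cC<\rk\cU$, and let $\iota:\cC\to\cU$ and $\iota':\cC\to\cU'$ be embeddings. Then for all $p\neq q$
$$
\cU_q\otimes\iota'\cC_p\ \subseteq\ \im r(p,q)+\iota\cC_q\otimes\cU'_p .
$$
\end{lemma}

\begin{proof}
Let $\pi:\cU\to\cD=\cU/\iota\cC$ be the projection, and consider
$$
\psi=(\pi\otimes1)\,r\,(\iota\otimes1):\ \cC_p\otimes\cU'_q\to\cD_q\otimes\cU'_p .
$$
Its residue is zero, so $\psi$ belongs to $\Hom(\cC,\cU')\otimes\Hom(\cU',\cD)$. Both factors are one-dimensional. Thus $\psi(c\otimes u)=\lambda\,\pi'(u)\otimes\iota'(c)$, where $\lambda\in\K$ does not depend on $(p,q)$, and $\pi':\cU'\to\cD$ is surjective by Lemma~\ref{farey}. If $\lambda\neq0$, the image of $\psi$ is $\cD_q\otimes\iota'\cC_p$, and the lemma follows.

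Suppose that $\lambda=0$, and fix $p$. As a function of $q$, the map $r(\iota\otimes1)$ is then a morphism $\cC_p\otimes\cU'\to\cC(p)\otimes\cU'_p$ whose residue is minus the identity. Choose $c\in\cC_p$ and $\xi\in(\cU'_p)^*$ with $\xi(\iota'c)\neq0$. The corresponding entry $\phi:\cU'\to\cC(p)$ has residue $u\mapsto-\xi(u)c$. Hence ${\rm tr}(\phi\iota')$ is a rational function on $X$ with exactly one pole, and this pole is simple. That is impossible.
\end{proof}

\subsection{The Feigin--Odesskii algebras are elliptic}

\begin{lemma}\label{ident}
Let $\tau\notin\frac1n\Lambda$, let $X=\C/\frac1n\Lambda$, and let $h$ be the class of $\tau$. Then $Q_{n,k}(E,\tau)=Q(\cE_0,h,P)$ for a stable bundle $\cE_0$ of type $(n,-k)$ and a suitable $P$.
\end{lemma}

\begin{proof}
Let $V$ have basis $x_i$, $i\in\Z/n$, and put $Sx_i=e(i/n)x_i$ and $Tx_i=x_{i+1}$. The relations of $Q_{n,k}(E,\tau)$ span $\im\rho(\tau)$, where
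$$
\rho(z)(x_i\otimes x_j)=\sum_{m\in\Z/n}\frac{\theta_{j-i+(k-1)m}(\tau-z)}{\theta_{j-i-m}(-z)\,\theta_{km}(\tau)}\,x_{j-m}\otimes x_{i+m}.
$$
The poles of $\rho$ are simple and lie in $\frac1n\Lambda$. Only the term $m=j-i$ has a pole at $0$, so the residue there is a non-zero multiple of the identity. By (\ref{theta}) (compare \cite[\S2]{CKS2}),
\begin{equation}\label{quasi}
\begin{aligned}
\rho(z+\tfrac1n)&=(1\otimes S^{-k})\rho(z)(S^k\otimes1),\\
\rho(z+\tfrac\eta n)&=e(\tau)(1\otimes T^{-1})\rho(z)(T\otimes1).
\end{aligned}
\end{equation}

For $y\in\C$, let $\cE_y$ be the bundle on $X$ whose sections are the $V$-valued functions satisfying
$$
f(u+\tfrac1n)=S^{-k}f(u),\qquad f(u+\tfrac\eta n)=e(ku+y)\,T^{-1}f(u).
$$
These conditions are compatible because $ST=e(\frac1n)TS$. Taking determinants shows that $\deg\cE_y=-k$. An endomorphism of $\cE_y$ is a $\Lambda$-periodic holomorphic matrix, hence constant. It commutes with $S^k$ and $T$, so it is scalar. Thus $\cE_y$ is stable.

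The line bundle $\det\cE_{y+\tau}\otimes\det\cE_y^{-1}$ has multipliers $1$ and $e(n\tau)$, so it is $\cO(h-0)$. Let $P$ have multipliers $1$ and $e((k+1)\tau)$. Then $nP=(k+1)h$. Since $\sigma^*\cE_y=\cE_{y-k\tau}$, we get $\Phi^i\cE_0=\cE_{i\tau}$. In the trivializations over $\C$, the identification of the fibre of $\cE_{i\tau}$ at $u=i\tau$ with $V$ is the identity, up to a scalar.

By (\ref{quasi}), for fixed $u'$ the function $u\mapsto\rho(u-u')$ is a morphism $\cE_y\otimes V\to V\otimes\cE_{y+\tau}(u')$. By uniqueness it is a non-zero multiple of the kernel of $(\cE_y,\cE_{y+\tau})$. Taking $u=(i+1)\tau$ and $u'=i\tau$ gives $R_i=\im\rho(\tau)$.
\end{proof}

\subsection{Lower estimate}

\begin{lemma}\label{lower}
For every string of rank $n$ we have $\dim A_{ij}\geq\binom{n+j-i-1}{j-i}$.
\end{lemma}

\begin{proof}
For $n=1$ this follows from (\ref{rank1}). Let $n\geq2$.

First let $\K=\C$, and write $X=\C/\frac1n\Lambda$. Tensoring a string by a line bundle does not change $A$. By the classification of stable bundles we may therefore assume that $\cV^i=\cE_{i\tau}$ for some $k$ and some $\tau\notin\frac1n\Lambda$. So $A_{ij}$ is the component of degree $j-i$ of $Q_{n,k}(E,\tau)$. Its dimension is upper semicontinuous in $\tau$, and points of infinite order are dense. The estimate follows from Theorem~\ref{cks}.

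In general, choose $L\in{\rm Pic}^0X$ with $nL=h$, so that $\cV^i\cong\cV^0\otimes L^i$. In characteristic zero these data are defined over an algebraically closed subfield which embeds in $\C$, and we are done.

In positive characteristic, lift $X$, $L$ and $\cV^0$ to the ring of Witt vectors of $\K$. The bundle lifts because the obstructions lie in $H^2$ of a curve. Lift $h$ to $n$ times the lift of $L$. On the geometric generic fibre $h\neq0$, and $\cV^0$ has only scalar endomorphisms by semicontinuity. So we obtain a string in characteristic zero. By Remark~\ref{family}, the dimension of $A_{ij}$ on the special fibre is at least its dimension on the generic fibre.
\end{proof}

\section{Proof of Theorem~\ref{main3}(a)}\label{s4}

Let $\cV^\bu$ be a string of type $(n,d)$ with $n\geq2$. There is a unique pair $(a,b)$ with $ad-nb=1$ and $0<a<n$. Any string $\cC^\bu$ of type $(a,b)$ is called a \emph{parent} of $\cV^\bu$.

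Fix a parent. By Lemma~\ref{farey}, every $\cC^m$ is a subbundle of every $\cV^j$ in a unique way. Let $W^m_j\subset V_j$ be its fibre at $p_j$. For fixed $m$, the quotients $\cV^j/\cC^m$, $j\in\Z$, form a string of rank $n-a$, and $\chi(\cV^j,\cV^j/\cC^m)=1$. Put
$$
A=A(\cV^\bu),\qquad B=A(\cC^\bu),\qquad D^m=A(\cV^\bu/\cC^m).
$$
Lemma~\ref{funct} gives a homomorphism $B\to A$, which maps $B_{m,m+1}$ onto $W^m_m$. It also gives surjections $A\to D^m$.

\begin{lemma}\label{span}
The kernel of $A_{ij}\to D^m_{ij}$ is $W^m_iA_{i+1,j}$. If, for each $m$ with $i\leq m\leq j$, the subspace $U_{mj}\subseteq A_{mj}$ maps onto $D^m_{mj}$, then
$$
A_{ij}=\sum_{m=i}^jB_{im}U_{mj}.
$$
\end{lemma}

\begin{proof}
The maps $\cV^s\to\cV^s/\cC^m$ are surjective on all fibres. By Lemma~\ref{funct}, the relations of $A$ therefore map onto those of $D^m$. So the kernel of $A\to D^m$ is the ideal generated by the spaces $W^m_s$, $s\in\Z$. Lemma~\ref{exch} with $(p,q)=(p_{s+1},p_s)$ gives
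$$
V_sW^m_{s+1}\subseteq W^m_sV_{s+1}\quad\text{in }A .
$$
Moving the factor from $W^m$ to the left proves the first claim. In particular $A_{ij}=U_{ij}+B_{i,i+1}A_{i+1,j}$. The second claim follows by induction on $j-i$.
\end{proof}

\begin{proposition}\label{kos}
For every string of rank $n$ we have $\dim A_{ij}=\binom{n+j-i-1}{j-i}$, and $A$ is Koszul. For every parent, the homomorphism $B\to A$ is injective.
\end{proposition}

\begin{proof}
We use induction on $n$. For $n=1$ there are no relations, and the claim is clear.

Let $n\geq2$. Choose $U_{mj}$ mapping isomorphically onto $D^m_{mj}$. By Lemma~\ref{span}, the multiplication map
\begin{equation}\label{pbw}
\bigoplus_{m=i}^jB_{im}\otimes U_{mj}\longrightarrow A_{ij}
\end{equation}
is onto. By induction, the dimension of its source is the coefficient of $t^{j-i}$ in $(1-t)^{-a}(1-t)^{-(n-a)}$. By Lemma~\ref{lower}, the map (\ref{pbw}) is bijective. This gives the dimension formula, and the summand $m=j$ shows that $B\to A$ is injective.

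It also shows that $A1_j\cong\bigoplus_mB1_m\otimes U_{mj}$ is a projective left $B$-module. By Lemma~\ref{span}, $\K_i\otimes_BA=1_iD^i$. Since $B$ is Koszul,
\begin{equation}\label{lin}
\Tor^A_s(1_iD^i,\K_j)=\Tor^B_s(\K_i,\K_j)=0\quad\text{for }j\neq i+s .
\end{equation}

Now fix one stable bundle $\cC$ of type $(a,b)$, and put $D=A(\cV^\bu/\cC)$. For each $i$ there is a parent with $\cC^i=\cC$. So (\ref{lin}) applies to $1_iD$ for every $i$. This means that the left $D$-module $\Tor^A_s(D,\K_j)$ is a direct sum of copies of $\K_{j-s}$. Consider the change of rings spectral sequence
$$
\Tor^D_{s'}\bigl(\K_i,\Tor_s^A(D,\K_j)\bigr)\ \Longrightarrow\ \Tor^A_{s+s'}(\K_i,\K_j).
$$
Since $D$ is Koszul by induction, the left side vanishes unless $j=i+s+s'$. Hence $A$ is Koszul.
\end{proof}

This proves Theorem~\ref{main3}(a). The quadratic dual of $Q$ consequently has Hilbert series $(1+t)^n$, so $Q$ has global dimension $n$.

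\section{Points of finite order}\label{s5}

In this section $h$ has finite order $\ell\geq2$. Then $p_{i+\ell}=p_i$, and $\cV^{i+\ell}\cong\cV^i$ for every string.

A \emph{line} in $\cV^\bu$ is a rank one string of subbundles $\cL^i\subseteq\cV^i$ obtained by passing to a parent repeatedly. A string of rank one is its own only line. The inclusions $\cL^i\subseteq\cV^i$ commute with the kernels by Lemma~\ref{funct}, and $A(\cL^\bu)\to A(\cV^\bu)$ is injective by Proposition~\ref{kos}. Given a line, let $y_i$ span $\cL^i_{p_i}\subseteq V_i$. Then all products $y_iy_{i+1}\cdots y_j$ are non-zero.

\subsection{Normal elements}

\begin{lemma}\label{normal}
Fix a line and an isomorphism $\phi:\cV^i\to\cV^{i+\ell}$. There is $c\in\K^*$ such that
$$
v\,y_{i+1}\cdots y_{i+\ell}=c\,y_i\cdots y_{i+\ell-1}\,\phi(v)\qquad\text{for all }v\in V_i .
$$
\end{lemma}

\begin{proof}
To simplify notation take $i=0$. Choose non-zero vectors $s_j\in\cL^{j+1}_{p_j}$ for $0\leq j<\ell$. For $v\in\cV^0_p$ put
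$$
\Theta_p(v)=r_{\ell-1}(p,p_{\ell-1})\cdots r_1(p,p_1)\,r_0(p,p_0)\,(v\otimes s_0\otimes\dots\otimes s_{\ell-1}).
$$
Here the tensor factors are numbered from $0$ to $\ell$, and $r_j$ acts on factors $j$ and $j+1$. Thus $\Theta_p(v)\in V_0\otimes\dots\otimes V_{\ell-1}\otimes\cV^\ell_p$. Multiplying the first $\ell$ factors gives a rational map
$$
\Psi:\cV^0\to A_{0\ell}\otimes\cV^\ell .
$$
It has at most simple poles, at the distinct points $p_0,\dots,p_{\ell-1}$. We show that it has none.

Let $1\leq j<\ell$. In the residue of $\Theta$ at $p_j$, the operator $r_j$ is replaced by the identity. The preceding operator $r_{j-1}(p_j,p_{j-1})$ has image $R_{j-1}$, in factors $j-1$ and $j$. The later operators do not act on these two factors. So the residue of $\Psi$ at $p_j$ is zero.

Near $p_0$, extend $v\in V_0$ to a local section $v(p)$ of $\cV^0$, and $s_0$ to a local section $s(p)$ of $\cL^1$. For a suitable local parameter $\varepsilon$ at $p_0$,
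$$
r_0(p,p_0)\bigl(v(p)\otimes s_0\bigr)=\varepsilon^{-1}v\otimes s(p)+g(p)
$$
with $g$ regular. The operators $r_1,\dots,r_{\ell-1}$ are regular at $p_0$. On the first summand they act through the rank one string $\cL^\bu$. By (\ref{rank1}), in that string $r_1,\dots,r_{\ell-2}$ do not vanish at $p_0$, while $r_{\ell-1}$ has a simple zero at $p_\ell=p_0$. This zero cancels $\varepsilon^{-1}$. The contribution of $g$ at $p_0$ lies in the image of $r_{\ell-1}(p_\ell,p_{\ell-1})$. Hence $\Theta$ is regular at $p_0$, and
\begin{equation}\label{value}
\Theta_{p_0}(v)\in c_1\,v\otimes y_1\otimes\dots\otimes y_\ell+V_0\otimes\dots\otimes V_{\ell-2}\otimes R_{\ell-1},
\end{equation}
where $c_1\neq0$ does not depend on $v$.

So $\Psi$ is regular. Since $\Hom(\cV^0,\cV^\ell)=\K\phi$, there is $z\in A_{0\ell}$ with $\Psi=z\otimes\phi$. To find $z$, take a non-zero $v\in\cL^0_p$ with $p\notin\{p_0,\dots,p_{\ell-1}\}$. Computing in $\cL^\bu$ and using (\ref{rank1}), we get $z=c_2\,y_0\cdots y_{\ell-1}$ with $c_2\neq0$. Finally, multiply all the factors in (\ref{value}). This gives $z\,\phi(v)=c_1\,v\,y_1\cdots y_\ell$.
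\end{proof}

\subsection{There are enough of them}

Call a two-sided ideal $J$ of a $\Z$-algebra $A$ \emph{large} if there is an integer $e$ such that $A_{ij}\subseteq J$ whenever $j-i\geq e$. Strings are counted up to isomorphism, so there are infinitely many of each coprime type.

\begin{lemma}\label{large}
Let $\cV^\bu$ be a string of type $(n,d)$, and let $(a,b)$ satisfy $a\geq1$ and $ad-nb=1$. Let $J$ be an ideal of $A(\cV^\bu)$. Suppose that the preimage of $J$ in $A(\cC^\bu)$ is large for all but finitely many strings $\cC^\bu$ of type $(a,b)$. Then $J$ is large.
\end{lemma}

\begin{proof}
We use induction on $n$, with $(a,b)$ fixed. If $n<a$, then all the maps $A(\cC^\bu)\to A(\cV^\bu)$ are onto by Lemma~\ref{farey}, and we are done. If $n=a$, then $n=1$ and $\cV^i=\cC^i(p)$ for a point $p$ independent of $i$. The map is then onto unless $p$ is one of the finitely many $p_i$, and again we are done.

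Let $n>a$. Choose a parent $\cC^\bu$ for which the preimage of $J$ is large, and use the notation of Section~\ref{s4}. There are only $\ell$ different quotients $D^m$. Let $J^m$ be the image of $J$ in $D^m$.

Let $\widetilde\cC^\bu$ be another string of type $(a,b)$. We have $\chi(\widetilde\cC^i,\cV^i/\cC^m)=1$, and the composite $\widetilde\cC^i\to\cV^i\to\cV^i/\cC^m$ is non-zero unless $\widetilde\cC^i\cong\cC^m$. Only finitely many strings have a term isomorphic to $\cC^m$. So $J^m$ satisfies the hypothesis of the lemma, and it is large by induction.

Take one integer $e$ that works for all the $J^m$ and for the preimage of $J$ in $B$. In Lemma~\ref{span} we may choose $U_{mj}\subseteq J$ whenever $j-m\geq e$. If $j-i\geq2e$, then every summand $B_{im}U_{mj}$ lies in $J$.
\end{proof}

\begin{lemma}\label{enough}
Let $N\geq1$. The ideal $J_N$ of $A(\cV^\bu)$ generated by the products $y_i\cdots y_{i+N-1}$, over all lines and all $i$, is large.
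\end{lemma}

\begin{proof}
This is clear in rank one. In higher rank, a line in a parent is a line in $\cV^\bu$. By induction on the rank, the preimage of $J_N$ in the algebra of every parent is large. Now apply Lemma~\ref{large}.
\end{proof}

\begin{proposition}\label{pi}
If $h$ has finite order, then $Q=Q(\cV,h,P)$ is a noetherian PI algebra. Hence it is an Auslander regular, Cohen--Macaulay domain, finite over its centre.
\end{proposition}

\begin{proof}
Since $nP=(1-d)h$, the point $P$ has finite order too. Let $N$ be a common multiple of the orders of $h$ and $P$, so that $\Phi^N\cong{\rm id}$. An isomorphism $\cV^i\to\cV^{i+N}$ is unique up to a scalar. It therefore induces a scalar map on $V=V_i=V_{i+N}$. For any line it takes $\cL^i$ to $\cL^{i+N}$, because each embedding of a parent is unique up to a scalar.

Fix a line and put $z_i=y_i\cdots y_{i+N-1}\in Q_N$. Then $z_{i+N}\in\K^*z_i$. Applying Lemma~\ref{normal} $N/\ell$ times gives constants $c_i\in\K^*$ with
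\begin{equation}\label{comm}
vz_{i+1}=c_iz_iv\qquad\text{for all }v\in V.
\end{equation}
Applying (\ref{comm}) $N$ times gives a constant $c$ with $uz_0=cz_0u$ for all $u\in Q_N$. The element $z_0^2$ is a non-zero multiple of $y_0\cdots y_{2N-1}\neq0$. Taking $u=z_0$ shows that $c=1$. So $z_0$ is central in the Veronese subalgebra $Q^{(N)}=\bigoplus_jQ_{jN}$.

Let $Z\subseteq Q_N$ be the span of the elements $z_0$ for all lines. By (\ref{comm}), the intersection of $J_N$ with $A_{0j}=Q_j$ is $ZQ_{j-N}$. By Lemma~\ref{enough}, $Q_j=ZQ_{j-N}$ for all large $j$. Thus $Q^{(N)}$ is a finite module over the central subalgebra $Y$ generated by $Z$, and $Y$ is a finitely generated commutative algebra.

Since $Q$ is generated in degree one, it is a finite $Q^{(N)}$-module on each side. It is therefore a finite $Y$-module on each side, and so it is noetherian. It embeds in the endomorphism ring of the finite right $Y$-module $Q$, so it is PI. Its global dimension is $n$, and Theorem~\ref{sz} applies.
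\end{proof}

\section{Proof of Theorem~\ref{main3}(b) and (c)}\label{s6}

\subsection{Reduction to a point of finite order}

The data $X,h,\cV,P$ are defined over a finitely generated subring $\Gamma\subset\K$. After inverting an element of $\Gamma$, we may assume that in every geometric fibre $X$ is smooth, $h\neq0$, the bundle $\cV$ has only scalar endomorphisms, and $nP=(1-d)h$.

The ring $\Gamma$ has a homomorphism to the algebraic closure of a finite field. By Chevalley's extension theorem for places, there is a valuation ring $O$ of $\K$ which contains $\Gamma$ and whose residue field $\kappa$ is algebraic over a finite field. The field $\kappa$ is algebraically closed because $\K$ is.

By Remark~\ref{family} we get a quadratic $O$-algebra $Q_O$ such that $Q_O\otimes\K=Q$, and such that $\overline Q=Q_O\otimes\kappa$ is an elliptic algebra over $\kappa$. Both are PHS by part (a), so the components of $Q_O$ are free $O$-modules of finite rank. Every point of an elliptic curve over $\kappa$ has finite order. So Proposition~\ref{pi} applies to $\overline Q$. We now lift its conclusions to $Q$, using that finitely generated torsion-free $O$-modules are free.

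\smallskip\noindent\emph{The algebra $Q$ is a domain.} A non-zero homogeneous element of $Q$ can be scaled so that it lies in $Q_O$ and has non-zero image in $\overline Q$. The product of two such elements has non-zero image in $\overline Q$.

\smallskip\noindent\emph{The algebra $Q$ is noetherian.} For a graded right ideal $I$ of $Q$, let $\overline I$ be the image of $I\cap Q_O$ in $\overline Q$. In each degree $I\cap Q_O$ is a direct summand of $Q_O$. So $\overline I$ is a right ideal with the same Hilbert series as $I$. A strictly ascending chain of graded right ideals in $Q$ would therefore give one in $\overline Q$. The same holds on the left, and a connected graded algebra which is graded noetherian is noetherian.

\smallskip\noindent\emph{The homological conditions.} Let $M\neq0$ be a finitely generated graded $Q$-module, on either side. Its Hilbert series has the form $f(t)(1-t)^{-n}$ for a Laurent polynomial $f$, and $\delta=\GK M$ is the order of the pole at $t=1$.

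Let $M_O$ be the $Q_O$-submodule generated by a finite set of homogeneous generators of $M$. Its components are free over $O$, so $\overline M=M_O\otimes\kappa$ has the same Hilbert series as $M$. The kernel of a map onto $M_O$ from a finitely generated graded free $Q_O$-module is, in each degree, a direct summand over $O$. It is finitely generated over $Q_O$ by Nakayama's lemma in each degree, because $\overline Q$ is noetherian.

Repeating this, we get a resolution of $M_O$ by finitely generated graded free modules, which stays exact after tensoring with $\K$ and with $\kappa$. In each degree, the dual complex consists of free $O$-modules of finite rank. Hence
$$
\dim\Ext^i_Q(M,Q)_s\leq\dim\Ext^i_{\overline Q}(\overline M,\overline Q)_s\qquad\text{for all }i,s .
$$
Since $\overline Q$ is Auslander regular and Cohen--Macaulay of Gelfand--Kirillov dimension $n$, it follows that
\begin{equation}\label{ext}
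\Ext^i_Q(M,Q)=0\ \text{ for }i<n-\delta,\qquad\GK\Ext^i_Q(M,Q)\leq n-i\ \text{ for all }i.
\end{equation}

Dualizing a finite free resolution of $M$ gives
$$
\sum_i(-1)^iH_{\Ext^i(M,Q)}(t)=f(t^{-1})(1-t)^{-n}.
$$
The right side is non-zero and has a pole of order $\delta$ at $1$. By (\ref{ext}) this forces $\Ext^{n-\delta}(M,Q)\neq0$. So $j(M)=n-\delta$, and $Q$ is Cohen--Macaulay. A non-zero graded submodule $N$ of $\Ext^i(M,Q)$ has $\GK N\leq n-i$, so $j(N)\geq i$. Thus $Q$ is Auslander regular. For $M=\K$ we have $f(t)=(1-t)^n$, and the last formula gives $H_{\Ext^n(\K,Q)}(t)=t^{-n}$. So $Q$ is Artin--Schelter regular. This proves (b).

\subsection{Polynomial identities}

The first half of (c) is contained in Proposition~\ref{pi}. For the second half, suppose that $Q$ is PI and $d\not\equiv1\pmod n$. We show that $h$ has finite order. By (b) and Theorem~\ref{sz}, $Q$ is finite over its centre.

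Let $\cC$ be a stable bundle of the parent type $(a,b)$. Then $a>1$, since $ad\equiv1\pmod n$. Put $D=A(\cV^\bu/\cC)$, and let $W_i\subset V$ be the fibre at $p_i$ of $\cC\subset\cV^i$. Equivalently, $W_i$ is the fibre at $0$ of $\Phi^{-i}\cC\subset\cV$. The algebra $D$ is the $\Z$-algebra of an elliptic algebra. By (b), a product of non-zero elements of $D_{ij}$ and $D_{jm}$ is non-zero.

By Lemma~\ref{span}, $Q/W_0Q=1_0D$, which is infinite dimensional. So some homogeneous central element $z$, of degree $s>0$, lies outside $W_0Q$. For $v\in W_0$ we have $zv=vz\in W_0Q$. Thus the product of the images of $z$ in $D_{0s}$ and of $v$ in $D_{s,s+1}$ is zero. Hence $v\in W_s$, and $W_s=W_0$.

This says that the composite $\Phi^{-s}\cC\to\cV\to\cV/\cC$ vanishes at the point $0$. Since $a>1$, Lemma~\ref{farey} shows that a non-zero morphism between these two bundles vanishes nowhere. So the composite is zero, and $\Phi^{-s}\cC\cong\cC$. By (\ref{shift}), $s(bh+aP)=0$. Multiplying by $n$ gives
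$$
0=s\bigl(nb+a(1-d)\bigr)h=s(a-1)h .
$$
So $h$ has finite order. This completes the proof of Theorem~\ref{main3}.

\section{Proof of Theorems~\ref{main1} and~\ref{main2} and the Calabi--Yau property}\label{s7}

We use the following facts from \cite{CKS1}.
\begin{itemize}\itemsep=-2pt
\item $Q_{n,k}(E,0)$ and $Q_{n,n-1}(E,\tau)$ are polynomial rings in the $x_i$.
\item For $\tau\in\frac1n\Lambda$, the algebra $Q_{n,k}(E,\tau)$ is a twist of $Q_{n,k}(E,0)$ by a linear automorphism of finite order.
\item For all $\tau\in\C$, the space $R(\tau)$ of relations is preserved by the operators $S$ and $T$ of Lemma~\ref{ident}, and is the image of an operator depending holomorphically on $\tau$.
\end{itemize}

If $\tau\in\frac1n\Lambda$, diagonalizing the twisting automorphism shows that $Q_{n,k}(E,\tau)$ is a quantum polynomial ring whose parameters are roots of unity. Such a ring has the properties in Theorem~\ref{main3}(a) and (b), and is finite over its centre.

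If $\tau\notin\frac1n\Lambda$, we apply Theorem~\ref{main3} by means of Lemma~\ref{ident}. Here $d=-k$, so $d\equiv1\pmod n$ exactly when $k=n-1$, and in that case the algebra is commutative. The point $h$ has finite order exactly when $\tau$ has finite order in $E$. This proves Theorem~\ref{main1}, and all of Theorem~\ref{main2} except the Calabi--Yau property.

Let $Q=Q_{n,k}(E,\tau)$, and let $w=w(\tau)$ span the line
$$
(Q^!_n)^*=\bigcap_{i=0}^{n-2}V^{\otimes i}\otimes R(\tau)\otimes V^{\otimes(n-2-i)}.
$$
A noetherian Koszul Artin--Schelter regular algebra of dimension $n$ has a Frobenius dual $Q^!$. It is $n$-Calabi--Yau if and only if the cyclic permutation of tensor factors multiplies $w$ by $(-1)^{n-1}$; see \cite[Theorem 9.2]{VdB} and \cite[\S6]{BSW}.

By the Frobenius property there is a unique $\nu\in GL(V^*)$ with $w(\xi\omega)=w(\omega\,\nu(\xi))$ for all $\xi\in Q_1^!$ and $\omega\in Q^!_{n-1}$. The operators $S$ and $T$ preserve the line $\C w$, so by uniqueness they commute with $\nu$. They act irreducibly, so $\nu$ is scalar. Hence the cyclic permutation multiplies $w(\tau)$ by a scalar $\lambda(\tau)$, and $\lambda(\tau)^n=1$.

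By Theorem~\ref{main1}, the dimensions of $R(\tau)$ and of the intersection above do not depend on $\tau$. So both spaces vary continuously with $\tau\in\C$, and $\lambda$ is constant. For the polynomial ring, $\lambda(0)=(-1)^{n-1}$. Therefore $Q$ is $n$-Calabi--Yau for every $\tau$, which completes the proof of Theorem~\ref{main2}.

\end{document}
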